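\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\Yt}{\widetilde{Y}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title{Singular ball quotients with a hyperbolic fundamental group}
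\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, for every $n\ge 2$, hyperbolic K\"ahler groups of cohomological dimension $2n$ fall into infinitely many quasi-isometry classes. Our examples are the fundamental groups of aspherical singular ball quotients. For $n\ge 3$, infinitely many classes are realized by smooth minimal $n$-folds of general type that attain equality in the Miyaoka--Yau inequality.
\end{abstract}

\section{Introduction}

A \emph{K\"ahler group} is the fundamental group of a compact K\"ahler manifold. It is difficult to construct infinite K\"ahler groups that are hyperbolic in the sense of Gromov. The classical examples are the cocompact lattices in $\PU(n,1)$, which act on the unit ball $\B\subset\C^n$. Further examples were obtained from branched covers by Mostow and Siu \cite{MS} and by Zheng \cite{Zheng} in dimension $2$, by Deraux \cite{Deraux} in dimension $3$, and by Stover and Toledo \cite{ST} in every dimension. Up to finite index, all of these are fundamental groups of closed negatively curved manifolds. Their Gromov boundaries are therefore spheres, and the topology of the boundary only records the dimension. This leaves a basic question, which to our knowledge has remained open: \emph{are there infinitely many quasi-isometry classes of hyperbolic K\"ahler groups of a given cohomological dimension?}

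A second question comes from uniformization. By Yau's theorem \cite{Yau}, smooth ball quotients are singled out among manifolds with ample canonical bundle by one relation between Chern numbers. Greb, Kebekus, Peternell and Taji extended this result to minimal models. For smooth varieties, their theorem reads as follows.

\begin{theorem}\label{thm-GKPT}\textup{\cite{GKPT}}
Let $X$ be a smooth complex projective variety of dimension $n\ge 2$ with $K_X$ nef and big. Suppose that $X$ satisfies the Miyaoka--Yau equality
\begin{equation}\label{eq-MY}
\left(2(n+1)\,c_2(X)-n\,c_1(X)^2\right)\cdot K_X^{n-2}=0.
\end{equation}
Then the canonical model of $X$ is the quotient of a smooth compact ball quotient by a finite group acting freely in codimension $2$.
\end{theorem}

M\"uller \cite{Mul2} has since characterized the smooth ball quotients among these varieties by means of higher Chern numbers. For surfaces, Equality \eqref{eq-MY} already forces $K_X$ to be ample, so that $\pi_1(X)$ is a cocompact lattice in $\PU(2,1)$. In higher dimension, Theorem \ref{thm-GKPT} only presents $\pi_1(X)$ as a quotient of a lattice. \emph{Does Equality \eqref{eq-MY} still restrict $\pi_1(X)$ to finitely many quasi-isometry classes?}

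We answer the first question positively and the second one negatively.

\begin{theorem}\label{thm-qi}
For every $n\ge 2$, there are infinitely many pairwise non-quasi-isometric torsion-free hyperbolic groups of cohomological dimension $2n$ that are fundamental groups of smooth projective $n$-folds. None of them is quasi-isometric to the fundamental group of a closed aspherical manifold.
\end{theorem}

In particular, none of these groups is quasi-isometric to one of the examples listed above.

\begin{theorem}\label{thm-MY}
For every $n\ge 3$, the $n$-folds in Theorem \ref{thm-qi} can be chosen to have a nef and big canonical bundle and to satisfy the Miyaoka--Yau equality \eqref{eq-MY}.
\end{theorem}

\medskip

Both statements follow from the next theorem, whose proof occupies Sections \ref{sec-lattices} to \ref{sec-cohomology}. For a prime $p$, we set $\zeta=e^{2i\pi/p}$. A singularity \emph{of type} $\frac1p(a_1,\ldots,a_n)$ is one that is analytically isomorphic to the origin in $\C^n/\grp{\diag(\zeta^{a_1},\ldots,\zeta^{a_n})}$.

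\begin{theorem}\label{thm-main}
Let $n\ge 2$, let $p$ be a prime, and let $a_1,\ldots,a_n\in\{1,\ldots,p-1\}$. There is a normal projective variety $Y$ of dimension $n$, with fundamental group $\pi$, such that the following holds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The variety $Y$ is the quotient of a smooth compact ball quotient by an automorphism of order $p$ whose fixed locus is finite and non-empty. Every singular point of $Y$ is of type $\frac1p(a_1,\ldots,a_n)$.
\item The universal cover of $Y$ is contractible, and $\pi$ is torsion-free and hyperbolic.
\item As abelian groups,
\[
H^k(\pi,\Z\pi)\simeq
\begin{cases}
\Z & \text{if } k=2n,\\
\bigoplus_{\mathbb{N}}\Z/p & \text{if $k$ is odd and } 3\le k\le 2n-1,\\
0 & \text{otherwise.}
\end{cases}
\]
\end{enumerate}
\end{theorem}

Here and below, fundamental groups and universal covers are those of the underlying topological spaces. If we write $Y=\Gamma\backslash\B$, then $\pi$ is the quotient of the lattice $\Gamma$ by the subgroup that its elements of finite order generate \cite{Armstrong}.

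\medskip

Let us outline the argument. In Section \ref{sec-lattices}, we obtain $\Gamma$ by adjoining an element of order $p$ to a principal congruence subgroup. A singular ball quotient is constructed by a similar enlargement in \cite[Sec.~7]{Mul1}. We need to control \emph{all} the elements of finite order that appear in this way. Congruences determine their eigenvalues, but this is not enough: a matrix with eigenvalues $(\zeta,1,\ldots,1)$ may fix a point of $\B$, or a hyperplane. We remove the ambiguity with Hilbert's reciprocity law. Arithmetic constraints of a similar kind are known for the elliptic points of Hilbert modular groups \cite{Prestel}.

In Section \ref{sec-geometry}, we take the level large. Every ball of a prescribed radius in $Y$ is then isometric to a ball in $\B$, or in the quotient of $\B$ by a group of order $p$. Both models are hyperbolic and uniformly contractible, and a local-to-global principle gives Item (2). This way of passing to a quotient group belongs to the geometric small cancellation theory of Delzant and Gromov \cite{DG}. In Section \ref{sec-cohomology}, we read Item (3) off the links of the singular points. Fujiwara and Manning \cite{FM} carry out an analogous computation for real hyperbolic manifolds whose cusps have been coned off. Theorem \ref{thm-qi} is deduced in Section \ref{sec-qi}. In Section \ref{sec-MY}, we choose the weights $a_i$ so that $Y$ has a crepant resolution, and we prove Theorem \ref{thm-MY}.

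Our smooth varieties contain rational curves, so they are not aspherical. The results say nothing on the quasi-isometry classes of fundamental groups of aspherical K\"ahler \emph{manifolds}.

\tableofcontents

\section{Lattices with one type of elliptic point}\label{sec-lattices}

Until the end of Section \ref{sec-cohomology}, we fix $n$, $p$ and $a_1,\ldots,a_n$ as in Theorem \ref{thm-main}. In this section, we construct the varieties of Item (1).

\begin{notation}
Let $E=\Q(e^{2i\pi/(8p)})$ and $F=E\cap\R$. Then $F$ is totally real, $E$ is a totally imaginary quadratic extension of $F$ containing $\zeta$, and $F\neq\Q$ since $\sqrt2\in F$. As $\O_F$ is a lattice in $F\otimes\R$, we can choose $\alpha\in\O_F$ such that $\alpha>0$ and $\sigma(\alpha)<0$ for every embedding $\sigma:F\to\R$ other than the inclusion. Consider the Hermitian form
\[
h(z,w)=-\alpha z_0\overline{w_0}+z_1\overline{w_1}+\ldots+z_n\overline{w_n}
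\]
on $\C^{n+1}$, with standard basis $e_0,\ldots,e_n$. It has signature $(n,1)$, and its conjugates by the other embeddings of $F$ are positive definite. We identify $\B$ with the set of $h$-negative lines. In the coordinates $z_i/z_0$, this is a round ball with center $o=[e_0]$.

Let $\Lambda=\O_E^{n+1}$, and let $\Gamma(1)$ be the stabilizer of $\Lambda$ in the unitary group $\U(h)$. It is discrete and cocompact in $\U(h)$ by \cite{BHC,MT}. Hence it acts properly and cocompactly on $\B$, with finite stabilizers. We denote by $\Gamma(N)$ the normal subgroup of matrices congruent to the identity modulo $N$. By Minkowski's lemma, it is torsion-free for $N\ge 3$. Finally, we set
\[
g=\diag(1,\zeta^{a_1},\ldots,\zeta^{a_n})\in\Gamma(1).
\]
In the coordinates $z_i/z_0$, it acts by $\diag(\zeta^{a_1},\ldots,\zeta^{a_n})$. So a non-trivial power of $g$ fixes no point of the closed ball other than $o$.
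\end{notation}

Let $S$ be the finite set of non-archimedean places of $F$ that divide $\alpha$ or ramify in $E$. For each place $v$, the squares form an open subgroup of $F_v^*$. We can thus fix an integer $N_0>n+1$ such that every element of $1+N_0\O_F$ is a square in $F_v$ for all $v\in S$.

\begin{definition}
A positive integer $N$ is \emph{admissible} if it is a multiple of $pN_0$. In that case, we set
\[
\Gamma_N=\Gamma(N)\rtimes\grp{g},\qquad M_N=\Gamma(N)\backslash\B,\qquad Y_N=\Gamma_N\backslash\B.
\]
\end{definition}

\begin{proposition}\label{prop-torsion}
Let $N$ be admissible. Then every element of finite order in the coset $\Gamma(N)g$ is conjugate to $g$ in $\U(h)$.
\end{proposition}

We first determine the eigenvalues. For a matrix $\gamma$ with $\gamma^p=1$, the projector onto its $\zeta^k$-eigenspace is
\[
P_k(\gamma)=\frac1p\sum_{j=0}^{p-1}\zeta^{-jk}\gamma^j .
\]

\begin{lemma}\label{lem-projectors}
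Let $N$ be admissible, and let $\gamma\in\Gamma(N)g$ have finite order. Then $\gamma^p=1$, and each $P_k(\gamma)$ has entries in $\O_E$ and is congruent to $P_k(g)$ modulo $N_0$. Moreover, $\gamma$ and $g$ have the same eigenvalues, with the same multiplicities.
\end{lemma}

\begin{proof}
The element $\gamma^p$ has finite order and lies in $\Gamma(N)$, so it is trivial. Since $\gamma^j\equiv g^j$ modulo $N$, the entries of $P_k(\gamma)-P_k(g)$ lie in $\frac Np\O_E\subset N_0\O_E$. The entries of $P_k(g)$ are $0$ or $1$, so $P_k(\gamma)$ is integral. The traces of $P_k(\gamma)$ and $P_k(g)$ are integers between $0$ and $n+1$ that are congruent modulo $N_0$. As $N_0>n+1$, they are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-torsion}]
Let $\gamma\in\Gamma(N)g$ have finite order, and let $P=P_0(\gamma)$. By Lemma \ref{lem-projectors}, the projector $P$ has rank one. It is self-adjoint for $h$, since $\gamma$ is unitary. Set $u=Pe_0$, and let $c$ be the coefficient of $e_0$ in $u$. Then
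\[
h(u,u)=h(u,e_0)=-\alpha c .
\]
Thus $c\in F$, and Lemma \ref{lem-projectors} gives $c\in 1+N_0\O_F$. In particular $c\neq0$, and $u$ spans the image of $P$.

We claim that $c$ is a local norm for the extension $E/F$ at every place $v$ of $F$ other than the inclusion $F\subset\R$. There are four cases.
\begin{enumerate}[label=(\arabic*)]
\item Suppose that $v$ is given by a real embedding $\sigma$. The conjugate form $h^\sigma$ is positive definite, so $-\sigma(\alpha)\sigma(c)>0$. Since $\sigma(\alpha)<0$, we get $\sigma(c)>0$.
\item Suppose that $v\in S$. Then $c$ is a square in $F_v$, hence a norm.
\item Suppose that $v$ splits in $E$. Then every element of $F_v^*$ is a norm.
\item Suppose that $v\notin S$ is inert. Denote by $\O_{E,v}$ and $\Lambda_v$ the completions of $\O_E$ and $\Lambda$. As $\alpha$ is a unit at $v$, the Hermitian lattice $\Lambda_v$ is unimodular. As $P$ is integral, there is an orthogonal decomposition
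\[
\Lambda_v=P\Lambda_v\oplus(1-P)\Lambda_v .
\]
Hence $P\Lambda_v=\O_{E,v}\,u'$, where $h(u',u')$ is a unit. Writing $u=\lambda u'$, we find
$c=-\alpha^{-1}\lambda\overline{\lambda}\,h(u',u')$.
Units are norms in an unramified extension, so $c$ is a norm.
\end{enumerate}
By Hilbert's reciprocity law, the number of places at which $c$ is not a local norm is even. So $c$ is a norm at the remaining place too, that is, $c>0$. Therefore $h(u,u)<0$.

The orthogonal complement of $u$ is then positive definite. By Lemma \ref{lem-projectors}, $\gamma$ acts on it with eigenvalues $\zeta^{a_1},\ldots,\zeta^{a_n}$. The vector $u/\sqrt c$ and an orthonormal eigenbasis of $u^\perp$ are the columns of an element of $\U(h)$ that conjugates $g$ to $\gamma$.
\end{proof}

\begin{corollary}\label{cor-singularities}
Let $N$ be admissible. Then every non-trivial finite subgroup of $\Gamma_N$ is conjugate to $\grp{g}$ in $\U(h)$, and $Y_N$ is a normal projective variety that satisfies Item \textup{(1)} of Theorem \ref{thm-main}.
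\end{corollary}

\begin{proof}
A non-trivial finite subgroup meets $\Gamma(N)$ trivially. It thus has order $p$ and is generated by an element of $\Gamma(N)g$, to which Proposition \ref{prop-torsion} applies.

The compact manifold $M_N$ has an ample canonical bundle, so its finite quotient $Y_N=M_N/\grp{g}$ is normal and projective. The fixed points of $g$ in $M_N$ are the images of the points of $\B$ with a non-trivial stabilizer in $\Gamma_N$. The point $o$ is one of these. By the first assertion, all the fixed points are isolated and give singularities of type $\frac1p(a_1,\ldots,a_n)$.
\end{proof}

\section{Hyperbolicity and asphericity for large level}\label{sec-geometry}

In this section, we establish Item (2) of Theorem \ref{thm-main}. We denote by $\Yt_N$ the universal cover of $Y_N$.

\begin{proposition}\label{prop-aspherical}
There is an admissible integer $N$ such that $\Yt_N$ is contractible and $\pi_1(Y_N)$ is an infinite torsion-free hyperbolic group.
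\end{proposition}

\subsection{Reminders on hyperbolic spaces}

In a metric space, we write $(x|y)_w=\frac12\left(d(x,w)+d(y,w)-d(x,y)\right)$. The space is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{eq-hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all points $x,y,z,w$. If Inequality \eqref{eq-hyp} holds for one point $w$ and all $x,y,z$, then the space is $2\delta$-hyperbolic \cite[1.1.B]{Gromov}. We denote by $B(x,r)$ the open ball of center $x$ and radius $r$, with the restricted metric.

We use two known results. The first one is Gromov's Cartan--Hadamard theorem, and the second one is due to Rips.

\begin{theorem}\label{thm-CH}\textup{\cite{Gromov,DG}, \cite[Thm.~A.1]{Coulon}}
For every $\delta>0$, there are $R_0>0$ and $\delta'>0$ with the following property. If all balls of radius $R_0$ in a simply-connected geodesic space $Z$ are $\delta$-hyperbolic, then $Z$ is $\delta'$-hyperbolic.
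\end{theorem}

The \emph{Rips complex} $\mathcal{R}_\ell(Z)$ is the simplicial complex whose simplices are the finite subsets of $Z$ of diameter at most $\ell$.

\begin{theorem}\label{thm-Rips}\textup{\cite[III.$\Gamma$.3.23]{BH}}
For every $\delta'>0$, there is $\ell>0$ such that $\mathcal{R}_\ell(Z)$ is contractible for every $\delta'$-hyperbolic geodesic space $Z$.
\end{theorem}

\subsection{The two local models}

We equip $\B$ with its Bergman metric. It is complete, with sectional curvature bounded above by a negative constant, so $\B$ is $\delta_0$-hyperbolic for some $\delta_0>0$. The quotients $Y_N$ and
\[
C=\grp{g}\backslash\B
\]
are geodesic spaces, the distance between two points being the distance between the corresponding orbits. The space $C$ does not depend on $N$.

\begin{lemma}\label{lem-conehyp}
The space $C$ is $2\delta_0$-hyperbolic.
\end{lemma}

\begin{proof}
Denote by $\bar x$ the image in $C$ of a point $x\in\B$. Since $g$ fixes $o$, we have $d(\bar x,\bar o)=d(x,o)$. Hence $(\bar x|\bar z)_{\bar o}\ge(x|z)_o$, with equality if $d(\bar x,\bar z)=d(x,z)$. Given three points of $C$, choose lifts $x,y,z$ such that $d(x,y)=d(\bar x,\bar y)$ and $d(y,z)=d(\bar y,\bar z)$. Then
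\[
(\bar x|\bar z)_{\bar o}\ge (x|z)_o\ge\min\{(\bar x|\bar y)_{\bar o},(\bar y|\bar z)_{\bar o}\}-\delta_0 .
\]
This is Inequality \eqref{eq-hyp} at the base point $\bar o$.
\end{proof}

\begin{lemma}\label{lem-contract}
For every $r>0$, there is $\varphi(r)\ge r$ such that every ball $B(x,r)$ of $\B$ or of $C$ is contained in a contractible subset of $B(x,\varphi(r))$.
\end{lemma}

\begin{proof}
The balls of $\B$ are contractible, so we only need to consider $C$. Let
\[
A_r=\{x\in\B\mid d(x,g^jx)\le 2r\text{ for some }1\le j\le p-1\}.
\]
This set is bounded. Otherwise, it would accumulate at a point of the boundary sphere fixed by some $g^j\neq 1$, and there is no such point. Choose $\rho>0$ with $A_r\subset B(o,\rho)$.

If $x\notin A_r$, then $B(x,r)$ is disjoint from its translates by the non-trivial powers of $g$. It maps homeomorphically onto $B(\bar x,r)$, which is thus contractible. If $x\in A_r$, then
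\[
B(\bar x,r)\subset B(\bar o,\rho+r)\subset B(\bar x,2\rho+r).
\]
The middle set is the quotient of a round ball by a linear group, so it contracts radially. We can take $\varphi(r)=2\rho+r$.
\end{proof}

We give $\Yt_N$ the length metric lifted from $Y_N$. It is a proper geodesic space, on which $\pi_1(Y_N)$ acts properly and cocompactly by isometries.

\begin{definition}
A metric space is \emph{$R$-modelled} if each of its balls of radius $R$ admits a center-preserving isometry onto a ball of radius $R$ in $\B$ or in $C$.
\end{definition}

\begin{lemma}\label{lem-modelled}
For every $R>0$, there is an admissible $N$ such that $Y_N$ is $R$-modelled.
\end{lemma}

\begin{proof}
Let $D\subset\B$ be a compact set with $\Gamma(1)\cdot D=\B$. Only finitely many elements of $\Gamma(1)$ move some point of $D$ by at most $4pR$. Choose an admissible $N$ such that $\Gamma(N)$ contains none of them, apart from the identity. Since $\Gamma(N)$ is normal in $\Gamma(1)$, we have
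\begin{equation}\label{eq-systole}
d(x,\gamma x)>4pR\qquad\text{for all } x\in\B \text{ and } \gamma\in\Gamma(N)\setminus\{1\}.
\end{equation}

Fix $x\in\B$. Let $T=\{\gamma\in\Gamma_N\mid d(x,\gamma x)\le 4R\}$, and let $H$ be the group generated by $T$. Suppose that $T$ contains an element $\gamma\neq 1$. By \eqref{eq-systole}, it does not lie in $\Gamma(N)$, so it generates $\Gamma_N/\Gamma(N)\simeq\Z/p$. For any $\gamma'\in T$, there is thus $0\le j\le p-1$ such that $\gamma'\gamma^j\in\Gamma(N)$. This product moves $x$ by at most $4pR$, so it is trivial. It follows that $H=\grp{\gamma}$, and the case $\gamma'=\gamma$ gives $\gamma^p=1$. By Corollary \ref{cor-singularities}, the space $H\backslash\B$ is therefore isometric to $C$. If instead $T=\{1\}$, it is $\B$ itself.

Let $y,z\in B(x,R)$, and let $\gamma\in\Gamma_N$ minimize $d(y,\gamma z)$. Then $d(y,\gamma z)\le d(y,z)<2R$, so
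\[
d(x,\gamma x)\le d(x,y)+d(y,\gamma z)+d(\gamma z,\gamma x)<4R,
\]
and $\gamma\in H$. The images of $y$ and $z$ are thus at the same distance in $H\backslash\B$ as in $Y_N$. In both quotients, the image of $B(x,R)$ is the ball of radius $R$ around the image of $x$. These two balls are hence isometric.
\end{proof}

\begin{corollary}\label{cor-modelled}
For every $R>0$, there is an admissible $N$ such that $\Yt_N$ is $R$-modelled.
\end{corollary}

\begin{proof}
By Lemma \ref{lem-modelled}, we can choose $N$ so that $Y_N$ is $\varphi(4R)$-modelled. By Lemma \ref{lem-contract}, every loop of length at most $4R$ in $Y_N$ then lies in a contractible subset. So a non-trivial deck transformation moves every point of $\Yt_N$ by more than $4R$. The estimate at the end of the previous proof now shows that the balls of radius $R$ in $\Yt_N$ map isometrically onto balls of radius $R$ in $Y_N$.
\end{proof}

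\subsection{From the local models to the universal cover}

\begin{proof}[Proof of Proposition \ref{prop-aspherical}]
We fix all the constants before choosing $N$. Theorem \ref{thm-CH} for $\delta=2\delta_0$ provides $R_0$ and $\delta'$. Theorem \ref{thm-Rips} for this $\delta'$ provides $\ell$. Define
\[
r_0=\ell,\qquad r_j=2\varphi(\ell+r_{j-1}+1)\quad\text{for } 1\le j\le 2n+1,
\]
which is an increasing sequence, and set $R=\max\{R_0,r_{2n+1}\}$. By Corollary \ref{cor-modelled}, choose an admissible $N$ such that $\Yt=\Yt_N$ is $R$-modelled.

\medskip
\noindent\underline{\emph{Step 1:}} The group $\pi_1(Y_N)$ is hyperbolic.

\smallskip
By Lemma \ref{lem-conehyp}, the balls of radius $R_0$ in $\Yt$ are $2\delta_0$-hyperbolic. By Theorem \ref{thm-CH}, the space $\Yt$ is $\delta'$-hyperbolic. It is quasi-isometric to $\pi_1(Y_N)$ by the \v{S}varc--Milnor lemma.

\medskip
\noindent\underline{\emph{Step 2:}} For $1\le k\le 2n$, every continuous map $f:S^k\to\Yt$ extends to the disk $D^{k+1}$.

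\smallskip
Triangulate $S^k$ so finely that the image of each simplex has diameter at most $\ell$. The restriction of $f$ to the vertices defines a simplicial map $S^k\to\mathcal{R}_\ell(\Yt)$. The target is contractible, by Step 1 and Theorem \ref{thm-Rips}. By relative simplicial approximation \cite{Zeeman}, this map extends to a simplicial map on a triangulation of $D^{k+1}$ that restricts to the given one on $S^k$. In other words, we can extend $f$ to the vertices of this triangulation, in such a way that two vertices of a same simplex are sent to points at distance at most $\ell$.

We now extend $f$ over the $j$-skeleton by induction on $j\le k+1$, so that the image of each $j$-simplex has diameter at most $r_j$. The simplices of $S^k$ already satisfy this bound. Let $\tau$ be a $j$-simplex not contained in $S^k$, with $j\ge1$, and let $y$ be the image of one of its vertices. The image of each facet of $\tau$ has diameter at most $r_{j-1}$ and contains a point at distance at most $\ell$ from $y$. Hence
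\[
f(\partial\tau)\subset B(y,\ell+r_{j-1}+1).
\]
As $\Yt$ is $R$-modelled and $r_j\le R$, Lemma \ref{lem-contract} shows that this ball lies in a contractible subset of $B(y,r_j/2)$. We extend $f$ over $\tau$ within that subset. This completes the induction.

\medskip
\noindent\underline{\emph{Step 3:}} We conclude.

\smallskip
The projective variety $Y_N$ is triangulable, so $\Yt$ is a simplicial complex of dimension $2n$. It is $2n$-connected by Step 2. By the theorems of Hurewicz and Whitehead, it is contractible. The group $\pi_1(Y_N)$ then has a finite classifying space, so it is torsion-free. It is non-trivial because $H_{2n}(Y_N,\Z)\neq0$, and hence it is infinite.
\end{proof}

\section{Concluding the proof of Theorem \ref{thm-main}}\label{sec-cohomology}

Only the cohomology of the group remains to be computed.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $N$ as in Proposition \ref{prop-aspherical}, and set $Y=Y_N$ and $\pi=\pi_1(Y)$. Items (1) and (2) hold by Corollary \ref{cor-singularities} and Proposition \ref{prop-aspherical}.

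Since $Y$ is a finite classifying space for $\pi$, we have $H^k(\pi,\Z\pi)\simeq H^k_c(\Yt)$ by \cite[VIII.7.5]{Brown}. Here and below, coefficients are in $\Z$. Let $\Sigma$ be the singular set of $\Yt$. It is closed and discrete. It is countably infinite, since $Y$ is singular and $\pi$ is infinite. Each point of $\Sigma$ has a neighborhood that is a cone over the lens space
\[
L=S^{2n-1}/\grp{\diag(\zeta^{a_1},\ldots,\zeta^{a_n})}.
\]
The complement $W=\Yt\setminus\Sigma$ is an oriented manifold of dimension $2n$. As $\Yt$ is contractible, the exact sequence of the pair and excision give
\begin{equation}\label{eq-links}
\widetilde H_j(W)\simeq H_{j+1}(\Yt,W)\simeq\bigoplus_{y\in\Sigma}\widetilde H_j(L)\qquad\text{for all } j\ge0 .
\end{equation}

For $k\ge2$, the discreteness of $\Sigma$ and Poincar\'e duality give
\[
H^k_c(\Yt)\simeq H^k_c(W)\simeq H_{2n-k}(W).
\]
For $1\le j\le 2n-2$, the group $H_j(L)$ is $\Z/p$ if $j$ is odd, and is trivial if $j$ is even. Together with \eqref{eq-links}, this proves Item (3) for $k\ge 2$.

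We have $H^0_c(\Yt)=0$, as $\Yt$ is connected and non-compact. Finally, consider the exact sequence
\[
H^0_c(\Sigma)\longrightarrow H^1_c(W)\longrightarrow H^1_c(\Yt)\longrightarrow 0 .
\]
Under the duality $H^1_c(W)\simeq H_{2n-1}(W)$, the first map sends the indicator function of a point $y\in\Sigma$ to the fundamental class of the link of $y$, up to sign. These classes generate $H_{2n-1}(W)$ by \eqref{eq-links}. So $H^1_c(\Yt)=0$.
\end{proof}

\begin{remark}
By Items (2) and (3), the group $\pi$ is a Poincar\'e duality group of dimension $2n$ over $\Z[1/p]$. The groups $H^k(\pi,\Z\pi)$ do not change when $\pi$ is replaced by a subgroup of finite index. Hence no such subgroup is a Poincar\'e duality group over $\Z$.
\end{remark}

\section{Proof of Theorem \ref{thm-qi}}\label{sec-qi}

We first show that the prime $p$ can be recovered from the large-scale geometry of the group.

\begin{proposition}\label{prop-qi}
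Let $\pi$ be as in Theorem \ref{thm-main}, and let $G$ be a finitely generated group quasi-isometric to $\pi$. Then $H^3(G,\Z G)\simeq\bigoplus_{\mathbb N}\Z/p$. In particular, the quasi-isometry class of $\pi$ determines $p$, and $G$ is not the fundamental group of a closed aspherical manifold.
\end{proposition}

\begin{proof}
The group $G$ is hyperbolic, and its Gromov boundary $\partial G$ is homeomorphic to $\partial\pi$ \cite[III.H]{BH}. By Bestvina and Mess \cite[Cor.~1.3]{BM}, every hyperbolic group $G$ satisfies $H^3(G,\Z G)\simeq\check H^2(\partial G,\Z)$, where $\check H$ denotes \v{C}ech cohomology. Thus $H^3(G,\Z G)\simeq H^3(\pi,\Z\pi)$. Since $3\le 2n-1$, this group is $\bigoplus_{\mathbb N}\Z/p$ by Theorem \ref{thm-main} (3).

If $G$ were the fundamental group of a closed aspherical manifold $Z$ of dimension $m$, then $H^3(G,\Z G)\simeq H^3_c(\widetilde Z)\simeq H_{m-3}(\widetilde Z)$ would be $0$ or $\Z$, a contradiction.
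\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-qi}]
Take any infinite set of primes. For each prime $p$ in it, choose any weights $a_1,\ldots,a_n$, a variety $Y$ as in Theorem \ref{thm-main}, and a projective resolution $X_p\to Y$. Resolving quotient singularities does not change the fundamental group \cite[Thm.~7.8]{Kollar}, so $\pi_1(X_p)\simeq\pi_1(Y)$. This group is torsion-free and hyperbolic. Its cohomological dimension is at most $2n$ by Item (2) of Theorem \ref{thm-main}, and at least $2n$ by Item (3). Proposition \ref{prop-qi} gives the remaining assertions.
\end{proof}

\section{Proof of Theorem \ref{thm-MY}}\label{sec-MY}

The previous proof leaves us free to choose the primes, the weights and the resolutions. We use a series of singularities studied by Dais and Henk \cite{DH}, and include a proof of the property that we need.

\begin{lemma}\label{lem-crepant}
Let $n\ge 2$, and let $p=(n-1)s+1$ be a prime, with $s\ge 1$. Then the singularity $\frac1p(1,\ldots,1,p-n+1)$ has a projective crepant resolution that is an isomorphism away from the origin.
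\end{lemma}

\begin{proof}
Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$. For $0\le k\le s$, set
\[
v_k=\frac1p\bigl(k,\ldots,k,\,p-k(n-1)\bigr),\qquad \sigma_k=\mathrm{Cone}(e_1,\ldots,e_{n-1},v_k).
\]
Note that $v_0=e_n$. Our singularity is the toric variety of the cone $\sigma_0$ for the lattice $\Z^n+\Z v_1$, which has covolume $1/p$. Each $v_k=kv_1-(k-1)e_n$ belongs to this lattice, and its coordinates add up to $1$.

For $1\le k\le s$, we have $v_k=\lambda v_{k-1}+\mu(e_1+\ldots+e_{n-1})$, where
\[
\lambda=\frac{p-k(n-1)}{p-(k-1)(n-1)}\in(0,1),\qquad \mu=\frac{k-\lambda(k-1)}{p}>0 .
\]
So $v_k$ lies in the interior of $\sigma_{k-1}$. The successive star subdivisions at $v_1,\ldots,v_s$ define a projective birational morphism that is an isomorphism away from the origin. The maximal cones of the resulting fan are $\sigma_s$ and the cones
\[
\mathrm{Cone}(e_1,\ldots,\widehat{e_i},\ldots,e_{n-1},v_{k-1},v_k),\qquad 1\le i\le n-1,\quad 1\le k\le s .
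\]
The generators of $\sigma_s$ have determinant $(p-s(n-1))/p=1/p$. For the other cones, the determinant is, up to sign,
\[
\frac{k\,\bigl(p-(k-1)(n-1)\bigr)-(k-1)\bigl(p-k(n-1)\bigr)}{p^2}=\frac1p .
\]
All the cones are thus smooth. The resolution is crepant, since the generators of all the rays lie on the hyperplane $x_1+\ldots+x_n=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-MY}]
By Dirichlet's theorem, there are infinitely many primes $p\equiv1$ modulo $n-1$. For each of them, let $Y$ be given by Theorem \ref{thm-main} with the weights $(1,\ldots,1,p-n+1)$. Let $q:M\to Y$ be the quotient map from the smooth ball quotient of Item (1). It is \'etale of degree $p$ over the smooth locus of $Y$. So $q^*K_Y=K_M$, and $K_Y$ is ample.

The resolution in Lemma \ref{lem-crepant} is the blow-up of an ideal of finite colength at the origin. We transport this ideal to each singular point of $Y$ by a local analytic isomorphism. Ideals of finite colength are algebraic, so we can blow them up and obtain a projective crepant resolution $f:X\to Y$. Then $K_X=f^*K_Y$ is nef and big. By the proof of Theorem \ref{thm-qi}, it only remains to check Equality \eqref{eq-MY} for $X$.

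For $m$ large and divisible, let $D\in|mK_Y|$ be a smooth divisor that avoids the singular points. Then $f$ is an isomorphism over a neighborhood of $D$, and $q$ is \'etale over that neighborhood. So $q^{-1}(D)\in|mK_M|$ is an \'etale cover of degree $p$ of $f^{-1}(D)\in|mK_X|$, under which the restriction of $T_X$ pulls back to the restriction of $T_M$. For every polynomial $Q$ of degree $n-1$ in the Chern classes, this yields
\begin{equation}\label{eq-chern}
K_X\cdot Q(X)=\frac1p\,K_M\cdot Q(M).
\end{equation}
As $n\ge3$, we can take $Q=(2(n+1)c_2-nc_1^2)(-c_1)^{n-3}$. By Hirzebruch's proportionality theorem \cite{Hirzebruch}, the Chern numbers of $M$ are proportional to those of $\mathbb P^n$, where $2(n+1)c_2=nc_1^2$. The right-hand side of \eqref{eq-chern} therefore vanishes, and $X$ satisfies Equality \eqref{eq-MY}.
\end{proof}

\begin{remark}
By \eqref{eq-chern}, all the Chern numbers of $X$ that involve $c_1$ are in the same proportions as those of a smooth ball quotient. This does not extend to the Euler number. Each exceptional fiber of $f$ has Euler number $p$, which is the number of maximal cones in Lemma \ref{lem-crepant}. If $Y$ has $t$ singular points, we thus have $c_n(X)=\frac1p c_n(M)+t\left(p-\frac1p\right)$.
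\end{remark}

\end{document}
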